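\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{cp}{Covering Problem}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\J}{\mathcal J}

\begin{document}
\title{Optimal almost covering by random generators of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for almost every $k$-tuple in a compact simple Lie group, $k\ge2$, most elements of the group are approximated by words of asymptotically the least length allowed by volume.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

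Approximating the elements of a compact group by short words in a few generators is a basic task in quantum computation, where the generators are called gates. Let $G$ be a compact connected simple Lie group of dimension $D$, with a bi-invariant Riemannian metric and Haar probability measure. Fix $k\ge2$. For $x\in G^k$, let $B_n(x)$ be the set of values of the words of length at most $n$ in $x_1^{\pm1},\dots,x_k^{\pm1}$. It has $O((2k-1)^n)$ elements. Hence its $\delta$-neighbourhood has negligible measure unless $n$ is at least about
\[
n(\delta)=\frac{D\log(1/\delta)}{\log(2k-1)} .
\]
We say that $x$ has \emph{optimal almost covering} if, for every $\eta>0$, the measure of the $\delta$-neighbourhood of $B_{(1+\eta)n(\delta)}(x)$ tends to $1$ as $\delta\to0$.

This is one of the defining properties of the golden gates of Sarnak \cite{Sa} and Parzanchevski and Sarnak \cite{PS}. These gates go back to Lubotzky, Phillips and Sarnak \cite{LPS}; see \cite{EP} for $\mathrm{PU}(3)$. They generate arithmetic groups, and the proofs rest on bounds of Ramanujan type for automorphic forms. Harrow, Recht and Chuang \cite{HRC} asked whether gates with no special structure achieve length $O(\log(1/\delta))$. For random gates the sharp form of this question is the following.

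\begin{cp}
Does almost every $x\in G^k$ have optimal almost covering?
\end{cp}

A spectral gap gives length $O(\log(1/\delta))$ \cite{HRC}, with a constant depending on the gap. Dense subgroups with algebraic entries have a gap, by Bourgain and Gamburd \cite{BG1,BG2} and Benoist and de Saxc\'e \cite{BdS}. For almost every tuple the existence of a gap is open; see \cite{GJS,PiS}. The Diophantine estimate of Kaloshin and Rodnianski \cite{KR} separates words of length $n$ in a generic pair of rotations only by $e^{-Cn^2}$. The Solovay--Kitaev theorem \cite{DN} applies to every dense subgroup and gives length $(\log(1/\delta))^{\alpha}$. Kuperberg \cite{Ku} obtained any $\alpha>1.44042\ldots$, and Yehuda \cite{Ye} recently improved the exponent for $\mathrm{SU}(2)$.

We answer the Covering Problem affirmatively, for every group and every number of generators.

\begin{theorem}\label{main}
Let $G$ be a compact connected simple Lie group and let $k\ge2$. Haar-almost every $x\in G^k$ has optimal almost covering.
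\end{theorem}

Doubling the length covers the whole group.

\begin{corollary}\label{cor}
For almost every $x\in G^k$ and every $\eta>0$, the set $B_{(2+\eta)n(\delta)}(x)$ is $\delta$-dense in $G$ for all small $\delta$.
\end{corollary}

In the language of \cite{Sa}, a random pair of gates has covering exponent at most $2$, which is the bound that the Ramanujan property gives for golden gates. Our method does not give a spectral gap or an efficient algorithm for finding the words. It also does not decide whether the constant $2$ can be lowered.

\section{Proofs}

We regard words as analytic functions of the generators. If they take too few values at many points, then their graphs meet very often. We show that this forces the number of words to be at least about $\delta^{-D}$. There are three difficulties. The graphs may be tangent to very high order, which we prevent by inserting short commutators into the words (\S\ref{low}). The remaining tangencies are controlled by an entropy inequality (\S\S\ref{local}--\ref{flat}). Finally, the graphs must cross in $D$ independent directions, and Ramsey's theorem provides these (\S\ref{ramsey}).

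The entropy inequality is related to the tangency and projection theorems of Wolff \cite{Wo}, Zahl \cite{Za} and Gan, Guo and Wang \cite{GGW}. Its proof borrows the iteration of Christ \cite{Ch}, the freezing of directions in the multilinear Kakeya problem \cite{BCT,Gu}, and the summation of entropy over scales \cite{HS}. The commutators are in the spirit of Solovay and Kitaev, and Lemma \ref{base} is a quantitative form of a classical leading-coefficient argument \cite{dG}.

\subsection{Reformulation}

Logarithms are to base $2$, and $h=\log(2k-1)$. Until \S\ref{last} we assume that $G$ is adjoint, so that $G\subset\mathrm{SO}(\g)$. We write $|\cdot|$ for the operator norm.

\begin{theorem}[counting form of the main theorem]\label{count}
Let $0<\eta<1/10$. For almost every $x$ and all large integers $N$, the set $B_{DN/h}(x)$ meets more than $2^{(1-5\eta)DN}$ dyadic cubes of side $2^{-N}$ in $\mathrm{End}(\g)$.
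\end{theorem}

Fix $\eta$. Implied constants may depend on everything that is chosen before $N$.

Let $\varrho$ be the rank of $G$, and let $\mathsf t:\mathbb R^\varrho/\mathbb Z^\varrho\to G$ parametrize a maximal torus. Since $G$ is a finite product of circle subgroups, there is a surjection $\mathsf c$ from a torus onto $G$ whose entries are trigonometric polynomials. Put
\[
x_i(y)=\mathsf c(\psi_i)\,\mathsf t(\phi_i)\,\mathsf c(\psi_i)^{-1},\qquad y=(\phi_i,\psi_i)_{i\le k}\in\mathbb R^d/\mathbb Z^d .
\]
The map $y\mapsto x(y)$ is analytic and onto, so a Borel set in $G^k$ is null if and only if its preimage is null. A word $w$ of length $O(N)$ is a trigonometric polynomial in $y$. At any real point its Taylor coefficients satisfy
\begin{equation}\label{taylor}
|w_\alpha|\le (CN)^{|\alpha|}/\alpha! .
\end{equation}

We use two standard inequalities of Remez type. For a polynomial $F$ of degree $l$ on $[-1,1]^d$, the set where $|F|\le\epsilon\sup|F|$ has measure $O(\epsilon^{1/l})$ \cite{BrG}. For a trigonometric polynomial of degree $l$, the supremum on a cube of side $\rho\le1/2$ is at least $\rho^{O(l)}$ times the global supremum.

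Let $v_+,v_-\in\g_{\mathbb C}$ be highest and lowest root vectors. By irreducibility and analyticity, we can fix $g_0\in G$ such that none of the four functions $\phi\mapsto\langle g_0\mathsf t(\phi)g_0^{-1}v_\pm,v_\pm\rangle$ vanishes identically. Call $y$ \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] The tuple $x(y)$ generates a dense subgroup.
\item[(G2)] As $Q\to\infty$, each of $\phi_1,\phi_2$ lies within $Q^{-1-1/\varrho+o(1)}$ of a rational point with common denominator at most $Q$.
\item[(G3)] The four functions are nonzero at $n\phi_i$ for all integers $n\ne0$ and all $i\le k$.
\end{enumerate}
Almost every $y$ is generic. For (G2), combine Dirichlet's theorem with the Borel--Cantelli lemma. We now fix a generic point $y^*$.

\subsection{Words with low order of contact}\label{low}

Put
\[
\beta=\frac1{14\varrho},\qquad J=7\varrho+1,\qquad R=\lceil 2J/\eta\rceil,\qquad b=\lceil D/\eta\rceil,\qquad M=\lceil N^{(1-\beta)/2}\rceil .
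\]
The essential point below is that $M$ is smaller than $\sqrt N$ by a power of $N$.

\begin{proposition}\label{design}
Fix an integer $S\ge b$ and a finite set $\Gamma$ of words. For large $N$ there are a set $\Sigma$ of words and words $X_{j,p}$ $(j\le R,\ p\le S)$ such that
\[
b\log|\Sigma|=(1-4\eta)DN+O(1)
\]
and each $\gamma\sigma X_{j,p}$, with $\gamma\in\Gamma$ and $\sigma\in\Sigma$, has length at most $DN/(hb)$. Moreover, for all $p_1<\dots<p_b$ and $\gamma_1,\dots,\gamma_b\in\Gamma$, the set $\Sigma^b$ splits into at most $R^2$ classes, each with a \emph{layer} $j\le R$, with the following property. For $\boldsymbol\sigma$ in a class of layer $j$, put
\[
W(\boldsymbol\sigma)=\gamma_1\sigma_1X_{j,p_1}\cdots\gamma_b\sigma_bX_{j,p_b}.
\]
Then for all but at most $2^{\eta DN/2}$ tuples $\boldsymbol\sigma'$ in the class of $\boldsymbol\sigma$, and every $y$ within $1/N$ of $y^*$, the function $W(\boldsymbol\sigma')W(\boldsymbol\sigma)^{-1}-1$ has a Taylor coefficient at $y$ of degree at most $M$ and norm at least $2^{-M}$.
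\end{proposition}

Let $Q=N^{1/2-3\beta}$. Let $y^0$ be obtained from $y^*$ by replacing $\phi_1,\phi_2$ with the rational points in (G2), whose denominators we call $Q_1,Q_2$. Then
\begin{equation}\label{near}
|y^0-y^*|\le N^{-1/2-\beta+o(1)} .
\end{equation}
We expand functions at $y^0$ in variables $\xi=(\xi_1,\xi_2,\dots)$. Here $\xi_1$ and $\xi_2$ are the increments of the first coordinates of $\phi_1$ and $\phi_2$, and the remaining variables are the increments of the $\psi_i$. All other coordinates stay fixed. With $\rho=2^{-\log^2N}$, put
\[
\|f\|=\sum_\alpha|f_\alpha|\rho^{|\alpha|},\qquad
\|f\|_{a,a'}=\sum_{\alpha_1<a,\ \alpha_2<a'}|f_\alpha|\rho^{|\alpha|}.
\]
Both are submultiplicative. Words of length $O(N)$ satisfy $\|w-w(y^0)\|=O(N\rho)$, and in particular $\|w\|\le2$. A set of words is \emph{$(M_0,P)$-separated} if $\|w^{-1}w'-1\|_{M_0,M_0}\ge2^{-P}$ for all distinct members $w,w'$.

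\begin{lemma}\label{base}
For large $\ell\le N$ there is a $(1,O(\ell\log^2N))$-separated set of at least $2^{(1-\eta)h\ell}$ words of length $\ell$.
\end{lemma}

\begin{proof}
Take the reduced words in which no letter is repeated more than $n_0$ times in a row. There are enough of them if $n_0$ is a large constant. For two distinct ones, $g=w^{-1}w'$ reduces to $x_{i_1}^{n_1}\cdots x_{i_s}^{n_s}$, where $1\le s\le2\ell$, $0<|n_e|\le2n_0$, and consecutive indices differ.

Set $\xi_1=\xi_2=0$. Let $Z(\theta)$ be a regular dominant circle in the torus. By varying the $\psi_i$ we can realize
\[
x_i=Z(i\theta)\,g_0\mathsf t(\phi_i)g_0^{-1}\,Z(-i\theta)
\]
for every $\theta$. The vectors $v_\pm$ span the extreme weight spaces of $Z$. Hence the top Fourier coefficient of $\theta\mapsto\langle gv_-,v_+\rangle$ is a product of $s$ of the numbers in (G3), evaluated at $y^0$. Its modulus is therefore at least $2^{-O(\ell)}$. Since $\langle v_-,v_+\rangle=0$, we get $\sup_\psi|g-1|\ge2^{-O(\ell)}$. Now apply the Remez inequality on a cube of side $\rho$.
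\end{proof}

Let $\alpha=(\alpha_1,\alpha_2)$. A \emph{link} with exponent $\alpha$ and axis $v$ is a word of the form
\[
X=1+a\,\xi_1^{\alpha_1}\xi_2^{\alpha_2}(\ad v+E),
\]
where $v\in\g$ is a unit vector, $a\ge2^{-O(|\alpha|)}$ is a real number, and $\|E\|=o(1)$.

\begin{lemma}\label{link}
There is $c>0$ with the following property. If $0<|\alpha|\le N^{1/3}$ and $U\subset\g$ is a proper subspace, there is a link with exponent $\alpha$ and length $O(Q|\alpha|^2)$ whose axis is at distance at least $c$ from $U$.
\end{lemma}

\begin{proof}
By (G1), simplicity and compactness, there are $c>0$ and a finite set of words $\gamma$ such that, for all unit vectors $v,v'$, one $\gamma$ satisfies $|[v,\gamma(y^0)v']|\ge c$ and another satisfies $\operatorname{dist}(\gamma(y^0)v,U)\ge c$.

The words $x_1^{Q_1}$ and $x_2^{Q_2}$ equal $1$ identically on $\xi_1=0$ and on $\xi_2=0$ respectively. They are links with exponents $(1,0)$ and $(0,1)$, and $\|E\|=O(N\rho)$. For larger $\alpha$, write $\alpha$ as a sum of two exponents whose degrees differ by at most one. Take links $X,X'$ with these exponents, conjugate $X'$ so that the bracket of the axes has norm at least $c$, and use
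\[
XX'X^{-1}X'^{-1}-1=(XX'-X'X)X^{-1}X'^{-1}.
\]
The new coefficient is at least $caa'$, and the new error is $O(\|E\|+\|E'\|+N\rho)$. The length is multiplied by at most $4$, up to an additive constant. There are at most $\log|\alpha|+1$ stages, so the final error is $N^{O(1)}\rho=o(1)$. One more conjugation moves the axis away from $U$.
\end{proof}

The next lemma multiplies the logarithm of the number of words by almost $B$, while the degree grows only by a factor $O(\sqrt B)$.

\begin{lemma}\label{slot}
Let $B,M_0\ge1$, and suppose that $M_1=(D+1)(R+1)\lceil\sqrt B\rceil M_0$ is at most $N^{1/3}/2$. There are words $X_{j,i}$ $(j\le R,\ i\le B)$ of length $O(QM_1^2)$ with the following property. Take $i_1<\dots<i_n\le B$ and $(M_0,P)$-separated sets $\mathcal A_1,\dots,\mathcal A_n$. For $\mathbf w\in\prod\mathcal A_e$ put $W_j(\mathbf w)=w_1X_{j,i_1}\cdots w_nX_{j,i_n}$, and assume these products have total length $O(N)$ before reduction. Let $T=\prod|\mathcal A_e|$. Then the tuples split into at most $R^2$ classes, each with a layer $j$, such that for every $\mathbf w$ at most $T^{2/R}$ members $\mathbf w'$ of its class satisfy
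\[
\|W_j(\mathbf w')-W_j(\mathbf w)\|_{M_1,M_1}\le2^{-P_1}.
\]
Here $P_1=P+O(M_1\log^2N)$.
\end{lemma}

\begin{proof}
Let $a_j=(D+1)\lceil\sqrt B\rceil M_0j$. Label the indices $i$ in lexicographic order by pairs $(i',i'')$ with $0\le i',i''<\lceil\sqrt B\rceil$. Let $X_{j,i}$ be a product of $D$ links with exponents
\[
\bigl(a_j+M_0((D+1)i'+e),\ M_0((D+1)i''+D-e)\bigr),\qquad e=1,\dots,D .
\]
By Lemma \ref{link} we may take their axes $v_1,\dots,v_D$ to have determinant bounded away from $0$. For a large constant $C_1$ put
\[
\Delta=2^{-P-C_1M_1\log^2N},\qquad |f|_j=10^j\Delta^{-1}\|f\|_{a_j,a_1},\qquad W(\mathbf w)=w_1\cdots w_n.
\]
From the exponents we see that $|W_j(\mathbf w)-W(\mathbf w)|_j=0$. We claim that
\begin{equation}\label{decode}
|W(\mathbf w)-W(\mathbf w')|_{j+1}\le10\ \text{ and }\ |W_j(\mathbf w)-W_j(\mathbf w')|_{j+1}\le10\quad\Longrightarrow\quad\mathbf w=\mathbf w'.
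\end{equation}

Suppose not. Let $e$ be the first index with $w_e\neq w_e'$, and put $g=w_e^{-1}w'_e$. With $U_l=w_1\cdots w_l$ we have
\[
W_jW^{-1}=\prod_lU_lX_{j,i_l}U_l^{-1},
\]
and the values of this product at $\mathbf w$ and $\mathbf w'$ differ by $O(\Delta)$ in $\|\cdot\|_{a_{j+1},a_1}$. Let $X$ be one of the links in $X_{j,i_e}$, with exponent $\alpha$, and truncate further to $\|\cdot\|_{\alpha_1+M_0,\alpha_2+M_0}$. The other links in $X_{j,i_e}$ and all later links become $1$, and the earlier factors are the same for $\mathbf w$ and $\mathbf w'$. So $gX-Xg$ is $O(\Delta)$ in this seminorm. Dividing by the monomial and the coefficient of the link gives, for each of the $D$ links,
\begin{equation}\label{comm}
\|[g,\ad v+E]\|_{M_0,M_0}\le2^{O(M_1)}\rho^{-2M_1}\Delta .
\end{equation}
Write $g=z+g'$ with $z$ scalar and $g'$ traceless. Only scalars commute with $\ad\g$, so $g'$ is bounded by a constant times $\sum_l\|[g,\ad v_l]\|_{M_0,M_0}$. Since $g$ preserves the inner product and the bracket, $z^2-1$ and $z-z^2$ are $O(\|g'\|_{M_0,M_0})$, and so is their sum $z-1$. The terms $[g,E]=[g-1,E]$ are negligible compared with $g-1$. Thus \eqref{comm} gives $\|g-1\|_{M_0,M_0}<2^{-P}$ if $C_1$ is large. This contradicts separation and proves \eqref{decode}.

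Let $n_j(\mathbf w)$ be the number of $\mathbf w'$ with $|W(\mathbf w')-W(\mathbf w)|_j\le4$. It is non-increasing in $j$ and lies in $[1,T]$. So there are $j,l\in\{1,\dots,R\}$ with
\[
n_j(\mathbf w)\le T^{1/R}n_{j+1}(\mathbf w),\qquad T^{(l-1)/R}\le n_{j+1}(\mathbf w)\le T^{l/R}.
\]
Choose one such pair $(j,l)$ as the class of $\mathbf w$. Consider the $\mathbf w'$ in this class with $|W_j(\mathbf w')-W_j(\mathbf w)|_{R+1}\le1$. By \eqref{decode}, the sets counted by their $n_{j+1}(\mathbf w')$ are disjoint. All of these sets lie in the set counted by $n_j(\mathbf w)$. Hence there are at most $T^{2/R}$ such $\mathbf w'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{design}]
Let $B=\lfloor N^\beta\rfloor$ and $\ell=\lfloor(1-\eta)DN/(hbB^J)\rfloor$, so that $\ell\asymp N^{1/2-\beta}$. Start from Lemma \ref{base} and apply Lemma \ref{slot} $J$ times, each time to $B$ copies of the current set. After each application, a greedy choice in the largest class gives a separated set of at least $T^{1-2/R}/R^2$ words.

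After $i$ steps the degree parameter is $O(B^{i/2})\le N^{1/4+\beta/2+o(1)}$. The links used in step $i$ have length $O(QB^i)=o(\ell B^{i-1})$. So the final words have length at most $(1+o(1))\ell B^J$, and the logarithm of their number is at least
\[
(1-2/R)^J(1-\eta)h\ell B^J-o(N)\ge(1-3\eta)DN/b-o(N).
\]
Let $\Sigma$ be a subset of the required size. Apply Lemma \ref{slot} once more, with $S$ in place of $B$, to the sets $\gamma_e\Sigma$. The new links have length $o(N)$. The final value of $P_1$ is at most $N^{1/2-\beta+o(1)}$, and $T^{2/R}\le2^{\eta DN/2}$.

For a non-exceptional pair, $f=W(\boldsymbol\sigma')W(\boldsymbol\sigma)^{-1}-1$ satisfies $\|f\|\ge2^{-P_1-1}$. If $f_\alpha$ now denotes the Taylor coefficients at $y$, then
\[
\|f\|\le\sum_\alpha|f_\alpha|\,(|y-y^0|+\rho)^{|\alpha|}.
\]
By \eqref{taylor} and \eqref{near}, the terms of degree $l$ sum to at most $(N^{1/2-\beta+o(1)})^l/l!$. So the terms of degree greater than $M$ contribute less than $2^{-M}$. Since $P_1=o(M)$, some coefficient of degree at most $M$ has norm at least $2^{-M}$.
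\end{proof}

\subsection{A local entropy inequality}\label{local}

In \S\S\ref{local}--\ref{flat} we restrict words of length $O(N)$ to a fixed line $t\mapsto y_0+tv$, where $v\in[-1,1]^d$. They become entire functions of $t$, bounded for $|\operatorname{Im}t|\le1/N$.

Let $m_0=\lceil\log N\rceil+2$, and let $t$ be a random point of $[0,2^{-m_0})$. Write $t_m$ for the dyadic interval of length $2^{-m}$ containing $t$, and $H$ for Shannon entropy. For a discrete random variable $Z$, define the \emph{deficiency}
\[
\df_{m,m'}(Z)=(m'-m)-H(t_{m'}\mid t_m,Z),\qquad \df(Z)=\sup_{m'}\df_{m_0,m'}(Z).
\]
It is non-negative and additive over consecutive ranges.

A random word $w$ is \emph{balanced} if the law of $(t,w)$ is at most $N^{O(1)}$ times the product of the uniform measure and a probability measure on words. In that case $\df(w)=O(\log N)$ and $\df(w,Z)\le H(Z)+O(\log N)$. Balance survives conditioning on an event of probability $N^{-O(1)}$.

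Given $L\ge1$ and a random word $w_0$, let $\J_{\lambda,m}$ be the dyadic cube of side $2^{-\lambda}$ containing the first $L$ Taylor coefficients of $\zeta\mapsto w_0(t+2^{-m}\zeta)$.

\begin{lemma}\label{entropy}
For every $K$ there is $C_K$ such that the following holds for all small $\kappa>0$ and all large $N$. Take integers $1\le r,L\le K$, $u\ge\log^2N$, $\lambda,m\ge u$, $0\le A\le N$ and $L\le s\le K(A+1)$. Let $w_0,\dots,w_r$ be random words with $w_0$ balanced. Let $c$ be a discrete random variable that determines matrices $c_1,\dots,c_r$ with $|c_i|\le2$ and $|\sum a_ic_i|\ge2^{-\kappa u}|a|$ for all $a\in\mathbb R^r$. Assume:
\begin{enumerate}
\item[(i)] for $1\le i\le r$ and complex $|\zeta|\le A+2$,
\[
\Bigl|(w_iw_0^{-1})(t+2^{-m}\zeta)-1-2^{-\lambda}c_i\Bigl(\frac\zeta{A+1}\Bigr)^s\Bigr|\le2^{-\lambda-u};
\]
\item[(ii)] $\df_{m,m+u}(w_i,c)\le\kappa u$ for $0\le i\le r$;
\item[(iii)] the laws of $(w_0,t_m)$ and $(w_0,t_m+A2^{-m})$ are within $\kappa$ in total variation.
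\end{enumerate}
Then
\[
H(\J_{\lambda+u,m}\mid\J_{\lambda,m},t)\ge(1-C_K\sqrt\kappa)\,rLu .
\]
\end{lemma}

\begin{proof}
In this proof implied constants depend only on $K$. Note that $\log N=o(\kappa u)$.

\emph{A walk on words.} Let $(t,w)$ have the law of $(t,w_0)$, and compute the cubes $\J$ from $(t,w)$. By (iii) we can choose $(I,w^0)$ with the law of $(t_m,w_0)$, independent of $t$ given $(t_m,w)$, so that the event
\[
\mathcal E=\{w^0=w,\ I=t_m+A2^{-m}\}
\]
has probability at least $1-\kappa$. Draw $c$ from its conditional law given $(t_m,w_0)=(I,w^0)$. For each $i=1,\dots,r$, perform the following pair of steps $L$ times, using fresh randomness.
\begin{itemize}
\item Draw $(\tau_n,w^n)$ from the law of $(t,w_i)$ given $(t_m,c,w_0)=(I,c,w^{n-1})$.
\item Draw $(\tau_{n+1},w^{n+1})$ from the law of $(t,w_0)$ given $(t_m,c,w_i)=(I,c,w^n)$.
\end{itemize}
At each step, $(I,c,\tau_n,w^{n-1},w^n)$ has the law of $(t_m,c,t,w_0,w_i)$, possibly with the two words exchanged. Let $w^*$ be the last word. Let $T$ be the list of the dyadic intervals of length $2^{-m-u}$ containing $\tau_1,\dots,\tau_{2rL}$, and put $\mathcal G=(t,I,c,w^*)$.

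Given $(I,c,w^n)$, the point $\tau_n$ is independent of all later steps. So (ii) and the chain rule, read backwards, give $H(T\mid I,c,w^*)\ge2rL(1-\kappa)u$.

We now condition further on $t_m$, then on $t$, then on $\J_{\lambda,m}$. Given $I$, the variable $T$ takes at most $2^{2rLu}$ values, and on $\mathcal E$ the interval $I$ determines $t_m$. So the first conditioning costs $O(\kappa u)$. The second costs at most the mutual information of $t$ and $w$ given $t_m$, which is at most $\df(w_0)=O(\log N)$. For the third, put $z_n=2^m(t-\tau_n)/(A+1)$. On $\mathcal E$, multiplying the estimates (i) gives, for $|\zeta|\le1$,
\begin{equation}\label{walk}
(w^*w^{-1})(t+2^{-m}\zeta)=1+2^{-\lambda}\Bigl(\sum_n\pm c_{i(n)}\Bigl(z_n+\frac\zeta{A+1}\Bigr)^s+O(2^{-u})\Bigr),
\end{equation}
where the signs alternate and $i(n)$ is the index used in step $n$. By Cauchy's estimates, $\mathcal G$ leaves only $O(1)$ possibilities for $\J_{\lambda,m}$ on $\mathcal E$. So the third conditioning also costs $O(\kappa u)$, and
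\begin{equation}\label{lower}
H(T\mid\J_{\lambda,m},\mathcal G)\ge2rLu-O(\kappa u).
\end{equation}

\emph{Decoding.} Let $u'=\lceil\sqrt\kappa\,u\rceil$. Let $\mathcal E'$ be the event that $\mathcal E$ holds and that $t$ and all the $\tau_n$ are pairwise at distance at least $2^{-m-u'}$. Given the later steps, the interval of length $2^{-m-u'}$ containing $\tau_n$ has entropy at least $u'-\kappa u$, out of a maximum of $u'$. It therefore lies among three prescribed intervals with probability $O(\sqrt\kappa)$. The same holds for $t$ given $t_m$ and the whole walk. Hence $\mathcal E'$ has probability $1-O(\sqrt\kappa)$.

On $\mathcal E$, the data $(\J_{\lambda+u,m},\mathcal G)$ determine the first $L$ Taylor coefficients of \eqref{walk} to within $O(2^{-\lambda-u})$. By the hypothesis on the $c_i$, they determine each of the sums
\begin{equation}\label{sums}
\sum_{n:\,i(n)=i}\pm z_n^{s-l},\qquad 0\le l<L,
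\end{equation}
to within $2^{-u+O(\kappa u)}$.

Fix $i$ and regard the sums \eqref{sums} as functions of $L$ of their $2L$ variables. Their Jacobian is
\[
\pm\prod_{l<L}(s-l)\cdot\prod_nz_n^{s-L}\cdot\prod_{n<n'}(z_n-z_{n'}).
\]
If $A\ge2$, then $|z_n|\ge1-2/(A+1)$, so $|z_n|^s$ is bounded below by a constant. If $A\le1$, then $s\le2K$. So on every cell of $T$ that meets $\mathcal E'$, the Jacobian has modulus at least $2^{-O(u')}$. Across one cell the sums vary by $O(2^{-u})$. By B\'ezout's theorem, each value has at most $s^L$ preimages with nonzero Jacobian. By the area formula, the cells compatible with the given sums have total volume at most $2^{-Lu+O(u')}$. There are thus at most $2^{Lu+O(u')}$ of them. Taking all $i$ together, and allowing for the complement of $\mathcal E'$, we obtain
\begin{equation}\label{upper}
H(T\mid\J_{\lambda+u,m},\mathcal G)\le rLu+O(\sqrt\kappa\,u).
\end{equation}
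The left side of \eqref{lower} minus the left side of \eqref{upper} is the mutual information of $T$ and $\J_{\lambda+u,m}$ given $(\J_{\lambda,m},\mathcal G)$. This is at most $H(\J_{\lambda+u,m}\mid\J_{\lambda,m},t)$.
\end{proof}

We fix
\[
\omega=\eta/4,\qquad L_0=\lceil10D/\omega\rceil,\qquad s_0=4L_0,\qquad K=s_0,
\]
and then a small $\kappa$ with $C_K\sqrt\kappa\le\omega$.

\subsection{Steep contacts}\label{steep}

Let $f=w'w^{-1}-1$ have Taylor coefficients $f_l$ at the point $t$ of the line. We call $f$ a \emph{contact} at $t$ if $|f_0|\le D2^{-N}$ and $|f_l|\ge2^{-M\log N}$ for some $1\le l\le M$. For a contact put
\[
e_l=\min(N,\lfloor-\log|f_l|\rfloor),\qquad \varphi(\mu)=\min_{1\le l\le M}(e_l+l\mu).
\]
The function $\varphi$ is increasing, concave and piecewise linear, with at most $M$ corners. We have $\varphi(\mu)\le M\log N+M\mu$, and $e_l\ge-O(l\log N)$ by \eqref{taylor}. Hence, whenever $\varphi(\mu)\ge\omega N/2$,
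\begin{equation}\label{tail}
\mu\ge\sqrt N\qquad\text{and}\qquad e_l+l\mu\ge\varphi(\mu)+(l-M)\mu/2\quad(l>M).
\end{equation}
Let $\mu_*=\varphi^{-1}(\omega N)$. The contact is \emph{flat} if the minimum defining $\varphi(\mu_*)$ is attained at some $l\le s_0$. Otherwise it is \emph{steep}.

\begin{proposition}\label{psteep}
Let $w_0,w_1$ be balanced, and suppose that $w_1w_0^{-1}-1$ is always a steep contact at $t$. Then $H(w_0)>DN$ for large $N$.
\end{proposition}

\begin{proof}
Take $r=1$, $L=L_0$ and $u=\lceil\log^2N\rceil$. Let $c$ record, for $1\le l\le M$, the integer $e_l$ and the matrix $2^{e_l}f_l$ rounded to precision $2^{-2u}$. Then $H(c)=O(Mu)$. For each integer $\lambda\in[\omega N/2,\omega N]$ define the following functions of $c$:
\[
\mu=\varphi^{-1}(\lambda),\qquad m=\lceil\mu+\log M\rceil+2,\qquad A+1=\lfloor2^{m-\mu}\rfloor\in[4M,8M].
\]
Let $s$ be the least minimizing index at $\mu$. Then $s_0<s\le M$.

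Call $\lambda$ \emph{good} for a value of $c$ if $\mu$ is at distance at least $2u$ from the corners of $\varphi$, and if, conditionally on this value,
\[
\df_{m-u,m+u}(w_i)\le\kappa^2/4\qquad(i=0,1).
\]
The corners exclude $O(M^2u)$ values of $\lambda$. The total conditional deficiency has mean at most $\df(w_0,c)+\df(w_1,c)=O(Mu)$. So on average $O(Mu^2)$ values of $m$ violate the second condition, and each corresponds to $O(M)$ values of $\lambda$. The expected number of bad $\lambda$ is therefore $O(M^2u^2)=o(N)$. Consequently some arithmetic progression of step $2u$ in our range has $(1+o(1))\omega N/(4u)$ terms, with an expected proportion $o(1)$ of bad ones.

Let $Y_\lambda$ record $m$, $A$, $s$ and whether $\lambda$ is good. It takes $O(N^3)$ values. Condition on a good value of $Y_\lambda$ that has probability at least $N^{-10}$. We check the hypotheses of Lemma \ref{entropy}.

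The word $w_0$ remains balanced, and (ii) holds by goodness. By Pinsker's inequality, given $(w_0,c,t_{m-u})$, the interval $t_m$ is on average within $\kappa/3$ of uniform in total variation. A shift by $A$ intervals changes the uniform law by $A2^{-u}=o(1)$. This gives (iii). For (i), note that $2^{\mu-m}(A+1)$ and $2^{\mu-m}(A+2)$ are within $1/(4M)$ of $1$. By \eqref{tail} and the distance from the corners, the Taylor terms other than the $s$-th sum to $O(M2^{-\lambda-2u})$. So (i) holds, with $c_1$ equal to the rounded matrix $2^{e_s}f_s$ times a factor in $[1/2,1]$. Hence the conditional entropy of $\J_{\lambda+u,m}$ given $(\J_{\lambda,m},t)$ is at least $Lu/2$.

Put $Z_\lambda=(Y_\lambda,\J_{\lambda,m})$. Let $\lambda'=\lambda+2u$, with associated integer $m'$. Steepness gives $m'-m\le2u/s_0+1$. Therefore $\lambda'-lm'\ge\lambda+u-lm$ for $l<L$, and $(Z_{\lambda'},Y_\lambda)$ determines $\J_{\lambda+u,m}$. It follows that
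\[
H(Z_{\lambda'}\mid t)\ge H(Z_\lambda\mid t)+H(\J_{\lambda+u,m}\mid Z_\lambda,t)-O(\log N).
\]
Sum over the progression and use $H(Z_\lambda\mid t)\le H(w_0)+O(\log N)$. We get $H(w_0)\ge(1-o(1))L\omega N/8>DN$.
\end{proof}

\subsection{Flat contacts}\label{flat}

Let $u=\lfloor\theta N\rfloor$, where the small constant $\theta>0$ is chosen below in terms of $G$, $\eta$ and $\kappa$ only. The \emph{type} of a flat contact is $(\bar e_1,\dots,\bar e_{s_0})$, where $\bar e_l$ is $e_l$ rounded down to a multiple of $\lfloor\kappa u/2\rfloor$. The number of types is bounded independently of $N$. Let $\dir(f_l)$ be the unit vector of $\g$ in the direction of the orthogonal projection of $f_l$ to $\ad\g$. If that projection is zero, let it be a fixed unit vector.

\begin{proposition}\label{pflat}
Fix $\epsilon_0>0$. Let $w_0,\dots,w_D$ be balanced, and suppose that $w_iw_0^{-1}-1=U_if^{(i)}U_i^{-1}$, where the $U_i$ are random words. Suppose that the $f^{(i)}$ are always flat contacts at $t$, all of one fixed type, and that for every $l\le s_0$
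\[
\Bigl|\bigwedge_{i=1}^DU_i(t)\dir(f^{(i)}_l)\Bigr|\ge\epsilon_0 .
\]
Then $H(w_0)\ge(1-2\eta)DN$ for large $N$.
\end{proposition}

\begin{proof}
Take $r=D$, $L=1$ and $A=0$. Let $c$ record the matrices $2^{\bar e_l}U_i(t)f^{(i)}_lU_i(t)^{-1}$, for $l\le s_0$ and $i\le D$, rounded to precision $2^{-2u}$. Then $H(c)=O(u)$. Put $\lambda(m)=\min_{1\le l\le s_0}(\bar e_l+lm)$.

Call an integer $m$ \emph{good} if $\lambda(m)\in[2\omega N,N-4u]$, if $m$ is at distance at least $3u$ from the corners of $\lambda(\cdot)$, and if condition (ii) of Lemma \ref{entropy} holds. Since $\df(w_i,c)=O(u)$, the last two requirements exclude $O(u/\kappa)$ integers. The implied constants here depend only on $D$ and $s_0$. Also $\lambda(m+1)-\lambda(m)\le s_0$. So if $\theta$ is small, we can choose at least $(1-3\omega)N/(u+s_0)$ good integers $m$ whose values $\lambda(m)$ differ pairwise by at least $u$.

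Fix a good $m$, put $\lambda=\lambda(m)$, and let $s$ be the minimizing index. For each of the contacts, flatness gives $\lambda\le\omega N+s_0(m-\mu_*)$. Thus $m\ge m-\mu_*\ge\omega N/s_0$, and this is at least $3u$ if $\theta$ is small. For $l>s_0$, using \eqref{tail} when $l>M$, we have
\[
e_l+lm\ge\omega N+l(m-\mu_*)\ge\lambda+(l-s_0)\omega N/s_0 .
\]
The terms with $l\le s_0$ and $l\ne s$, including $l=0$, are $O(2^{-\lambda-3u})$ on $|\zeta|\le2$. On this disc $U_i$ varies by $O(N2^{-m})$. So (i) holds, with $c_i$ the rounded matrix of index $(s,i)$.

We have $|c_i|\le2$. Since $e_s<N$, we also have $|c_i|\ge2^{-\kappa u/2-2}$. Evaluating (i) at $\zeta=1$, where $w_iw_0^{-1}\in G$, shows that $c_i$ is within $O(2^{-u})$ of $\ad\g$. The hypothesis on the exterior product now gives $|\sum a_ic_i|\ge2^{-\kappa u}|a|$. Condition (iii) is trivial.

Since $L=1$, the cube $\J_{\lambda,m}$ is simply the cube of side $2^{-\lambda}$ containing $w_0(t)$. Lemma \ref{entropy} and the chain rule give
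\[
H(w_0)\ge(1-\omega)Du\cdot\frac{(1-3\omega)N}{u+s_0}\ge(1-2\eta)DN. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{count}}\label{ramsey}

Call $y$ \emph{$N$-bad} if $B_{DN/h}(x(y))$ meets at most $2^{(1-5\eta)DN}$ dyadic cubes of side $2^{-N}$. Let $\Omega$ be the cube of side $2^{-m_0}$ centred at $y^*$. We claim that for large $N$ the proportion of $N$-bad points in $\Omega$ is at most $N^{-2}$.

The claim implies the theorem. Indeed, let $E$ be the set of centres for which it holds for all $N\ge N_0$. Covering $E$ by such cubes with bounded overlap shows that the $N$-bad points of $E$ have measure $O(N^{-2})$. Now apply the Borel--Cantelli lemma and let $N_0\to\infty$.

To prove the claim we choose, in this order, a large integer $S$, a small $\epsilon>0$ and a finite set $\Gamma$ of words, as described below. We then apply Proposition \ref{design}.

\emph{Partners.} Given a point $y$ and a direction $v\in[-1,1]^d$, perform the following experiment. Choose $\sigma_p\in\Sigma$ and $\gamma_p\in\Gamma$, for $p\le S$, uniformly and independently, and put $V_{j,p}=\gamma_p\sigma_pX_{j,p}$. For each $b$-element set $\pi\subset\{1,\dots,S\}$, the tuple $\boldsymbol\sigma=(\sigma_p)_{p\in\pi}$ has a class, a layer and a word $W(\boldsymbol\sigma)$. Independently for each $\pi$, choose a \emph{partner} $\boldsymbol\sigma'$ uniformly among the tuples of the same class for which $W(\boldsymbol\sigma')(y)$ and $W(\boldsymbol\sigma)(y)$ lie in the same cube of side $2^{-N}$. Put $f^\pi=W(\boldsymbol\sigma')W(\boldsymbol\sigma)^{-1}-1$, expanded at $y$ in the direction $v$. Whatever $y$ and $v$ are, the partner is uniformly distributed on $\Sigma^b$. It is independent of the $\gamma_p$ and of the $\sigma_p$ with $p\notin\pi$.

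Now let $y\in\Omega$ be $N$-bad and let $v$ be uniform. The partner is exceptional, in the sense of Proposition \ref{design}, with probability at most
\[
R^2\,2^{(1-5\eta)DN}\,2^{\eta DN/2}\,|\Sigma|^{-b}=o(1).
\]
If it is not exceptional, some homogeneous Taylor component of $f^\pi$, of degree between $1$ and $M$, has supremum at least $2^{-O(M)}$ on $[-1,1]^d$. By the Remez inequality, its value at $v$ has norm at least $2^{-M\log N}$ with probability $1-o(1)$. So with probability $1-o(1)$ all the $f^\pi$ are contacts.

\emph{Independent directions.} For $p_1<p_2<\cdots$, let $\pi_i=\{p_i,\dots,p_{i+b-1}\}$ be the $i$-th \emph{window}. Given $j$ and $l$, put
\[
a_i=(V_{j,p_1}\cdots V_{j,p_{i-1}})(y)\,\dir(f_l^{\pi_i}).
\]
A set of $b+D-1$ positions has $D$ windows. We colour it by the following data:
\begin{itemize}
\item the layer $j$ of its first window;
\item whether $f^{\pi_1}$ is steep or flat, and its type if it is flat;
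\item for each $l\le s_0$, the least $e\in\{2,\dots,D\}$ with $|a_1\wedge\dots\wedge a_e|\le\epsilon^{3^e}$, or $\infty$ if there is none.
\end{itemize}
The number of colours does not depend on $N$, $S$, $\epsilon$ or $\Gamma$. By Ramsey's theorem we can choose $S$ so that there is always a set of $2(b+D)$ positions whose $(b+D-1)$-subsets all have the same colour. Its first $b+D$ windows have the same layer, and they are all steep or all flat of the same type.

Suppose that for some $l$ the common value $e$ is finite. Let $E_i$ be the span of $a_i,\dots,a_{i+e-2}$. For $i\le b+D$ these vectors have exterior product of norm greater than $\epsilon^{3^{e-1}}$. Hence $a_{i+e-1}$ is within $\epsilon^{2\cdot3^{e-1}}$ of $E_i$. For $i<b+D$ it follows that every unit vector of $E_{i+1}$ is within $O(\epsilon)$ of $E_i$. Therefore $a_{b+D}$ is within $C\epsilon$ of the span of $a_1,\dots,a_{D-1}$, where $C$ depends only on $b$ and $D$.

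For fixed positions, $j$ and $l$, this last event is unlikely. The span is a proper subspace that depends only on the first $b+D-2$ positions and their partners. On the other hand $a_{b+D}=U\gamma(y)a$, where $\gamma=\gamma_{p_{b+D-1}}$ is independent of the span, of the orthogonal matrix $U$ and of the unit vector $a$. For Haar-random $g$, the probability that $ga$ is within $2C\epsilon$ of a given hyperplane tends to $0$ with $\epsilon$, uniformly in $a$ and the hyperplane. By (G1), we can choose $\Gamma$ so that its values at $y^*$ approximate Haar measure as well as we wish. So we can choose $\epsilon$ and $\Gamma$ such that the union of these events, over all positions, $j$ and $l$, has probability at most $1/4$.

We conclude that with probability at least $1/2$ there is a set of $b+D-1$ positions with the following property. Its $D$ windows have a common layer; they give contacts that are all steep or all flat of one type; and $|a_1\wedge\dots\wedge a_D|>\epsilon^{3^D}$ for every $l\le s_0$.

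\emph{Conclusion.} Suppose that the claim fails for arbitrarily large $N$. Choose $y_0$ uniformly in the threefold dilate of $\Omega$, choose $v$ uniformly, and choose $t$ uniformly in $[0,2^{-m_0})$. Run the experiment at $y=y_0+tv$. The event just described has probability $\gg N^{-2}$. We can fix $y_0$, $v$, the positions, the layer $j$ and the type so that it still has probability $\gg N^{-2}$.

Let $w_0=V_{j,p_1}\cdots V_{j,p_{b+D-1}}$, and let $w_i$ be obtained from $w_0$ by replacing the $i$-th window with its partner. Each $w_i$ is independent of $t$, and so are the subwords belonging to a window or to its partner. After conditioning on our event, all these words are therefore balanced. Each of them has entropy at most
\[
(b+D)\log|\Sigma|+O(1)\le(1-3\eta)DN+O(1).
\]
In the steep case this contradicts Proposition \ref{psteep}, applied to the first window and its partner. In the flat case it contradicts Proposition \ref{pflat}, with $U_i=V_{j,p_1}\cdots V_{j,p_{i-1}}$. The claim follows. \qed

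\subsection{Proof of Theorem \ref{main}}\label{last}

Now let $G$ be arbitrary. Apply Theorem \ref{count} to its adjoint group, for a sequence of $\eta$ tending to $0$. For almost every $x$, the group generated by $x$ is dense, and $B_{DN/h}(x)$ contains a $2^{-N}$-separated set of size $2^{DN-o(N)}$. Let $\nu_N$ be the uniform measure on this set. Let $P_\delta$ be the normalized indicator function of the $\delta$-ball about $1$. Then $\|\nu_N*P_{2^{-N}}\|_2=2^{o(N)}$. We remove the factor $2^{o(N)}$ by convolving with short words.

We need the $L^2$-flattening lemma of Benoist and de Saxc\'e \cite[\S2]{BdS}, in the following form. \emph{Given $\alpha,\kappa'>0$ there is $\epsilon_1>0$ such that the following holds for small $\delta$. Let $\nu$ be a symmetric probability measure with $\|\nu*P_\delta\|_2^2\ge\delta^{-\alpha}$. Suppose that for every $\rho\ge\delta$, the measure $\nu*\nu$ gives mass at most $\delta^{-\epsilon_1}\rho^{\kappa'}$ to the $\rho$-neighbourhood of every coset of a proper closed connected subgroup. Then
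\[
\|\nu*P_\delta*\nu*P_\delta\|_2\le\delta^{\epsilon_1}\|\nu*P_\delta\|_2 .
\]}

For a nontrivial irreducible representation $\pi$, let $|\pi|$ be the square root of its Laplace eigenvalue. Then $|\pi|\ll\dim\pi\ll|\pi|^D$, and there are $O(l^D)$ representations with $|\pi|\le l$. By Plancherel's theorem,
\begin{equation}\label{planch}
\|\pi(\nu)\|^2\ll|\pi|^{-1}\|\nu*P_\delta\|_2^2\qquad\text{when }\delta|\pi|\text{ is small}.
\end{equation}
Fix a small $\epsilon>0$, and let $N'$ be a power of two in $[\epsilon N/2,\epsilon N]$. Let $F$ be the convolution of $\nu_N$ with a smooth probability density supported in the $2^{-N}$-ball, chosen so that $\|F\|_2=2^{o(N)}$ and $\|\nabla F\|_2\le2^{N+o(N)}$.

\emph{Low frequencies.} By \eqref{planch}, $\|\pi(\nu_n)\|\le|\pi|^{-1/3}$ if $n$ is large and $2^{n/4}\le|\pi|\le2^{n/2}$. Let $\vartheta$ be the convolution of $6D$ copies of $\nu_n$ for each large power of two $n\le N'$, together with $\lfloor\sqrt N\rfloor$ steps of the lazy simple random walk on the generators. It is supported on words of length $O(\epsilon N)$, with an implied constant independent of $\epsilon$. Apart from a fixed finite set of representations, we have $\|\pi(\vartheta)\|\le|\pi|^{-2D}$ for $|\pi|\le2^{N'/2}$. By density, $\|\pi(\vartheta)\|\to0$ for each fixed $\pi$. Dominated convergence gives
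\[
\sum_{0<|\pi|\le2^{N'/2}}(\dim\pi)^2\|\pi(\vartheta)\|^2\longrightarrow0 .
\]

\emph{Middle frequencies.} The $\rho$-neighbourhood of a coset of a proper closed connected subgroup has volume $O(\rho^c)$, uniformly, for some $c>0$. Indeed, it lies in a set $\{g:|\langle\operatorname{Ad}(g)a,a'\rangle|\le C\rho\}$ with $a,a'$ unit vectors. Put $\delta=2^{-3N}$. For $\delta\le\rho\le1$, the measure $\nu_{N'}$ gives such a neighbourhood mass at most
\[
2^{o(N)}\max(\rho,2^{-N'})^c\le\delta^{-o(1)}\rho^{c\epsilon/6}.
\]
The same bound holds for the convolution powers of $\nu=\check\nu_{N'}*\nu_{N'}$, where the check denotes inversion. Apply the flattening lemma a bounded number of times, with $\alpha=\epsilon/24$. We find that a bounded power $\nu^{*n}$ satisfies $\|\nu^{*n}*P_\delta\|_2^2\le2^{\epsilon N/8}$. By \eqref{planch} there is $c_\epsilon>0$ with
\[
\|\pi(\nu_{N'})\|\le2^{-c_\epsilon N}\qquad\text{for }2^{N'/2}<|\pi|\le2^{2N}.
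\]

\emph{High frequencies.} The components of $F$ with $|\pi|>2^{2N}$ have total norm at most $2^{-2N}\|\nabla F\|_2=o(1)$.

The three estimates together give $\|\vartheta*\nu_{N'}*F-1\|_2\to0$. So the support of $\vartheta*\nu_{N'}*F$ has measure $1-o(1)$. This support lies within $2^{-N}$ of the words of length $(1+O(\epsilon))DN/h$. Since $\epsilon$ is arbitrary, taking $N=\lceil\log(1/\delta)\rceil$ for a given accuracy $\delta$ proves Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cor}}

For small $\delta$, the $\delta/2$-neighbourhood $E$ of $B_{(1+\eta/2)n(\delta)}(x)$ has measure greater than $1/2$, by Theorem \ref{main}. So $E$ meets $gE^{-1}$ for every $g\in G$, and $g$ is a product of two elements of $E$. By bi-invariance of the metric, $g$ is within $\delta$ of a word of length at most $(2+\eta)n(\delta)$. \qed

\end{document}
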